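# A family with one Kähler fibre has Kähler very general fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if one fibre of a smooth family of compact complex manifolds over a connected complex manifold is Kähler, then the very general fibre is Kähler. This was conjectured by Demailly and Păun. We also show that every fibre carries a closed positive $(1,1)$-current of positive volume. The proof rests on a Kähler criterion valid on all compact complex manifolds, and on a minimum principle that prevents the Hodge decomposition of $H^2$ from degenerating.

## 1. Introduction

A *family* $\pi:\mathcal X\to B$ is a proper holomorphic submersion with connected fibres $X_t$. The Kähler locus $B_K=\{t: X_t\text{ is Kähler}\}$ is open [KS] but need not be closed [Hi]. Angella and Kasuya [AK] showed that the $\partial\bar\partial$-lemma is not closed under deformation either. They ended by recalling the conjecture that Fujiki's class $\mathcal C$, the class of manifolds bimeromorphic to Kähler manifolds, is closed.

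The underlying question is how much Kähler geometry can be lost in a deformation. Demailly and Păun conjectured that the Kähler property is lost only on a countable union of proper analytic subsets of the base [DP, Conjecture 5.1].

Call a subset of $B$ *thin* if it lies in a countable union of locally closed complex submanifolds of positive codimension. Let $\nabla^{1,1}$ be the projection of the Gauss–Manin connection to the real $(1,1)$-classes.

**Theorem A.** *Let $\mathcal X\to B$ be a family over a connected complex manifold, with one Kähler fibre. There is a thin set $E\subset B$ such that $X_t$ is Kähler for every $t\notin E$. Moreover, $\nabla^{1,1}$-parallel transport along piecewise smooth paths in $B\setminus E$ identifies the Kähler cones.*

In particular $B_K$ is dense and connected, and over a curve at most countably many fibres are non-Kähler. The case of an irreducible singular base follows by resolving the base.

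As in [LS], the analytic subsets in the conjecture are understood to be locally closed. Over a curve this makes no difference. In general, the assertion about cones is false with globally closed subsets [LS, Example 9].

**Previous results.** The conjecture is classical for surfaces, and Catanese proved it for tori [Ca]. The strongest results I know are those of Liu and Shen [LS]. They obtain the conclusion of Theorem A in each of the following cases:

- the Kähler fibre has vanishing real first Chern class (see also Li [Li2]);
- the Kähler fibre has $h^{2,0}=0$, using Rao's theorem on limits of Moishezon manifolds;
- all fibres are assumed to lie in $\mathcal C$.

Theorem A needs none of these hypotheses.

Our second result includes the exceptional fibres. Write $T_{ac}$ for the absolutely continuous part of a current $T$.

**Theorem B.** *In the situation of Theorem A, every fibre $X_t$ carries a closed positive $(1,1)$-current $T$ with $\int_{X_t}T_{ac}^n>0$, where $n=\dim X_t$. If $X_t$ has no proper analytic subset of positive dimension, then $X_t$ is Kähler.*

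Li [Li1] constructed such a current when all fibres over a punctured disc are Kähler and, in addition, $\pi$ is a Kähler morphism over some open set.

Boucksom [Bo] conjectured that a manifold carrying such a current lies in $\mathcal C$. By Theorem B, his conjecture implies that every fibre lies in $\mathcal C$. We do not prove this last statement unconditionally.

The main tool is a Kähler criterion. Let $\theta$ be a smooth closed real $(1,1)$-form on a compact connected complex manifold $Y$. A *diagonal potential* for $\theta$ is a $(\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta)$-plurisubharmonic function on $Y\times Y$ whose Lelong numbers along the diagonal are at least some $\delta>0$. Good resolutions are defined in §2.

**Theorem C.** *Let $\theta$ be a smooth closed real $(1,1)$-form on any compact complex manifold $X$. The following are equivalent.*

1. *There is a smooth function $u$ with $\theta+dd^cu>0$.*
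2. *Every irreducible analytic set $Z\subseteq X$ of positive dimension has a good resolution $f:Y\to Z$ such that $f^*\theta$ has a diagonal potential.*

This is a transcendental analogue of Grauert's ampleness criterion [Gr]. Unlike the numerical criterion of [DP], it does not assume that $X$ is Kähler.

**Outline and credits.** We prove Theorem C in §3. In §4 we show that limits of Kähler classes with volume bounded below have diagonal potentials. In §5 we deduce that a very general limit of Kähler fibres is Kähler, provided the Hodge decomposition of $H^2$ survives in the limit. In §6 we prove that it does survive.

Concentrating Monge–Ampère mass is an idea from [De2, DP]; see [TW] for the Hermitian setting. The gluing along subvarieties follows [DP, §3]. Bounding masses with Gauduchon metrics goes back to Popovici [Po]. Liu and Shen [LS] also argue at a very general boundary point of $B_K$. The use of torsion in $R^2\pi_*\mathcal O$ and the averaging over circles, needed only for Theorem B, follow Rao and Li; see [Li2, §3] and [LS, §1.2]. The main new steps are Propositions 3.1 and 6.3.

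## 2. Conventions and standard facts

Manifolds are second countable, and $dd^c=i\partial\bar\partial$. A function $\varphi\not\equiv-\infty$ is *$\theta$-psh* if it is quasi-plurisubharmonic and $\theta+dd^c\varphi\ge0$. A *Kähler current* is a closed $(1,1)$-current dominating a Hermitian form. Over a ball we trivialize a family smoothly and identify all the groups $H^2(X_t,\mathbb R)$ with one normed space $(H,|\cdot|)$.

We use the following facts.

**(F1)** Suppose $t_j\to t_0$, and forms $\theta_j$ on $X_{t_j}$ converge uniformly to $\theta$ on $X_{t_0}$. Any sequence of $\theta_j$-psh functions with supremum $0$ has a subsequence converging in $L^1$ to a $\theta$-psh function. This is the usual compactness theorem, applied in holomorphic product charts.

**(F2)** The Lelong number $\nu(\psi,y)$ of a $\theta$-psh function is upper semicontinuous in $(\psi,y)$, for the $L^1$ topology on $\psi$. It does not decrease under restriction to a submanifold. For $\delta>0$, the set $\{y:\nu(\psi,y)\ge\delta\}$ is a proper analytic subset [Si].

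**(F3)** On a compact complex manifold, a Kähler current is $dd^c$-cohomologous to a Kähler current that is smooth outside a proper analytic subset [De1]. Every proper analytic subset $A$ is the polar set of a quasi-psh function that is smooth off $A$ and has logarithmic poles along $A$.

**(F4)** A Kähler form on one fibre extends to a smooth family of Kähler forms on nearby fibres, and the Kähler classes are open in the bundle of real $(1,1)$-classes. The Green operator of the $\bar\partial$-Laplacian in bidegree $(p,q)$ varies smoothly where $h^{p,q}$ is constant [KS].

**(F5)** On a compact Kähler manifold, the Kähler cone is a connected component of the set of real $(1,1)$-classes $a$ with $\int_Za^{\dim Z}>0$ for all irreducible analytic $Z$ [DP, Theorem 0.1].

**(F6)** If $a$ is a Kähler class on an $n$-fold, every smooth volume form of total mass $a^n$ equals $\omega^n$ for some Kähler form $\omega\in a$ [Y].

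Thin sets have real Hausdorff codimension at least two. So the complement of a thin set in a connected manifold is dense and is connected by piecewise smooth paths. The critical values of a holomorphic map form a thin set, by stratification and the rank theorem.

A *good resolution* of an irreducible analytic set $Z\subset X$ is a holomorphic surjection $f:Y\to Z$ from a compact connected manifold, together with an effective divisor $D\subset Y$, possibly zero, such that:

- $f$ maps $Y\setminus D$ isomorphically onto $Z\setminus f(D)$;
- $\mathcal O(-D)$ has a metric whose curvature form $\kappa$ is positive on $\ker df$.

Embedded resolution by blow-ups [BM] gives a good resolution. If $\gamma$ is a Hermitian form on $X$, then $Nf^*\gamma+\kappa>0$ for large $N$. Also $dd^c\log|s_D|^2\ge\kappa$, where $s_D$ is the canonical section of $\mathcal O(D)$. Hence $Y$ is Kähler if $X$ is, and

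$$
f^*\theta+dd^c\varphi\ge\varepsilon f^*\gamma
\ \Longrightarrow\
f^*\theta+dd^c\Big(\varphi+\frac{\varepsilon}{N}\log|s_D|^2\Big)\text{ is a Kähler current.}
\tag{2.1}
$$

## 3. The Kähler criterion

Let $(X,\gamma)$ be a compact Hermitian manifold and $\theta$ a smooth closed real $(1,1)$-form. We say that $\theta$ is *Kähler near* a compact set $A$ if $\theta+dd^cu>0$ on a neighbourhood of $A$ for some $u\in C^\infty(X)$.

**Proposition 3.1.** *Let $f:Y\to X$ be a holomorphic map from a compact connected manifold. Suppose that $\theta_Y=f^*\theta$ has a diagonal potential, and that $\theta$ is Kähler near $f(A)$ for every proper analytic subset $A\subset Y$. Then $\theta_Y+dd^c\varphi\ge\varepsilon f^*\gamma$ for some quasi-psh $\varphi$ and some $\varepsilon>0$.*

The idea is to use a diagonal potential $g$ as a substitute for a Kodaira map, sending $x$ to the function $g(x,\cdot)$. The fibres of this map lie in proper analytic sets, because $g(x,\cdot)$ has a pole at $x$. We then patch local Kähler potentials with a partition of unity pulled back from the target.

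*Proof.* Let $g$ be a diagonal potential, with Lelong numbers at least $\delta$ along the diagonal. Fix a volume form $dV$ on $Y$.

*Step 1: a partition of unity on a space of potentials.* By (F1), the set

$$
\mathcal Q=\Big\{\psi\ \ \theta_Y\text{-psh}:\int_Ye^\psi dV=1\Big\}
$$

is compact in $L^1$, and its elements are uniformly bounded above. For $\psi\in\mathcal Q$ put $A_\psi=\{y:\nu(\psi,y)\ge\delta\}$. By (F2) this is a proper analytic set, and $\{(\psi,y):y\in A_\psi\}$ is closed. Since $Y$ is compact, the condition $f(A_\psi)\subset U$ is open in $\psi$ for every open $U\subset X$.

The hypothesis and compactness therefore give finitely many open sets $U_i\subset X$, functions $u_i\in C^\infty(X)$, and a constant $c>0$ such that

$$
\theta+dd^cu_i\ge c\gamma\quad\text{on }U_i,
$$

and the open sets $\mathcal Q_i=\{\psi:f(A_\psi)\subset U_i\}$ cover $\mathcal Q$.

Choose positive continuous functions $h_1,h_2,\dots$ spanning a dense subspace of $C^0(Y)$. The functions $L_k(\psi)=\log\int e^\psi h_k\,dV$ are continuous and separate the points of $\mathcal Q$. By compactness, the diameters of the fibres of

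$$
L=(L_1,\dots,L_N):\mathcal Q\to\mathbb R^N
$$

tend uniformly to zero as $N\to\infty$. Fix $N$ so that each fibre lies in some $\mathcal Q_i$. Then the open sets $\mathbb R^N\setminus L(\mathcal Q\setminus\mathcal Q_i)$ cover $\mathbb R^N$. A subordinate smooth partition of unity $(\chi_i)$ satisfies

$$
\chi_i(L(\psi))>0\ \Longrightarrow\ f(A_\psi)\subset U_i.
\tag{3.1}
$$

*Step 2: pulling back to $Y$.* Put $h_0=1$ and

$$
\varphi_k(x)=\log\int_Ye^{g(x,y)}h_k(y)\,dV(y),\qquad 0\le k\le N.
$$

Each $g(\cdot,y)$ is $\theta_Y$-psh or identically $-\infty$, so each $\varphi_k$ is $\theta_Y$-psh. The differences $\ell_k=\varphi_k-\varphi_0$ are defined off the null set $\{\varphi_0=-\infty\}$ and are bounded. Write $\ell=(\ell_1,\dots,\ell_N)$.

If $\varphi_0(x)>-\infty$, then $\psi_x=g(x,\cdot)-\varphi_0(x)$ lies in $\mathcal Q$, and $L(\psi_x)=\ell(x)$. By (F2), $x\in A_{\psi_x}$. So (3.1) shows that $\chi_i(\ell(x))>0$ implies $f(x)\in U_i$. Hence

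$$
\sum_i\chi_i(\ell)\,f^*(\theta+dd^cu_i)\ge cf^*\gamma\quad\text{almost everywhere.}
\tag{3.2}
$$

*Step 3: patching.* Define

$$
w=\sum_i\chi_i(\ell)\,(u_i\circ f),
$$

$$
T=\sum_{k=0}^N(\theta_Y+dd^c\varphi_k)+\sum_{k=1}^N\big(\theta_Y+dd^c\log(e^{\varphi_k}+e^{\varphi_0})\big).
$$

Every summand of $T$ is positive. We claim that for some $C>0$,

$$
\theta_Y+dd^cw+CT\ \ge\ \sum_i\chi_i(\ell)\,f^*(\theta+dd^cu_i)-\frac c2f^*\gamma.
\tag{3.3}
$$

First let the $\varphi_k$ be arbitrary smooth $\theta_Y$-psh functions on an open set, with a given bound on $|\ell|$. Then $-T\le dd^c\ell_k\le T$, and

$$
T\ \ge\ \theta_Y+dd^c\log(e^{\varphi_k}+e^{\varphi_0})\ \ge\ \frac{e^{\ell_k}}{(1+e^{\ell_k})^2}\,i\partial\ell_k\wedge\bar\partial\ell_k.
$$

By the chain rule, $\pm dd^c(\chi_i(\ell))$ and $i\partial(\chi_i(\ell))\wedge\bar\partial(\chi_i(\ell))$ are bounded above by a multiple of $T$. Also $i\partial(u_i\circ f)\wedge\bar\partial(u_i\circ f)$ is bounded by a multiple of $f^*\gamma$. Expand $dd^cw$ and apply the Cauchy–Schwarz inequality to the cross terms. This gives (3.3), with $C$ depending only on $c$, the $\chi_i$, the $u_i$ and the bound on $|\ell|$.

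In general, write $\theta_Y=dd^c\rho$ in a chart and regularize the psh functions $\rho+\varphi_k$ by convolution. Their differences are the convolutions of the $\ell_k$, so they obey the same bound and converge almost everywhere. Thus (3.3) passes to the limit in the sense of currents.

By (3.2), the left side of (3.3) is at least $\frac c2f^*\gamma$. It has the form $(1+C(2N+1))\theta_Y+dd^cv$ with $v\in L^1$. Dividing by $1+C(2N+1)$ proves the proposition. ∎

**Proof of Theorem C.** Assume (1). By (2.1) there is a Kähler current $f^*\theta+dd^c\varphi$ on $Y$. Add to $\varphi(x)+\varphi(y)$ a small multiple of a quasi-psh function with logarithmic poles along the diagonal. This gives a diagonal potential.

Assume (2). We show by induction on $p$ that $\theta$ is Kähler near every analytic set $W$ of dimension at most $p$. The case $p=0$ is clear, and the case $W=X$ is (1).

Let $\dim W=p\ge1$. For each $p$-dimensional component $Z$ of $W$, take $f:Y\to Z$ as in (2). Proposition 3.1 applies, by the induction hypothesis. By (2.1) and (F3), the class of $f^*\theta$ contains a Kähler current that is smooth off a proper analytic set.

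The potentials of these currents give an analytic set $A\subset W$ of dimension less than $p$, such that $W\setminus A$ is a $p$-dimensional manifold, and a smooth function $\psi$ on $W\setminus A$, bounded above, with $\theta+dd^c\psi\ge\varepsilon\gamma$ there. After adding a small multiple of a function from (F3) and decreasing $\varepsilon$, we may assume that $\psi\to-\infty$ along $A$.

By induction there are a smooth $u$ and a neighbourhood $U$ of $A$ with $\theta+dd^cu>0$ near $\overline U$. Subtract a constant from $u$ so that $\psi>u+2$ on $W\cap\partial U$. Then choose a neighbourhood $U'\Subset U$ of $A$ with $\psi<u-2$ on $(W\setminus A)\cap\overline{U'}$.

Extend $\psi$ smoothly to a neighbourhood in $X$ of the compact set $W\setminus U'$, and add a large multiple of the squared distance to $W$. This leaves $\psi|_W$ unchanged and makes $\theta+dd^c\psi$ positive in all directions near $W\setminus U'$.

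Now take $u$ on $U'$, a regularized maximum of $u$ and $\psi$ on $U\setminus U'$, and $\psi$ outside $U$. These patch to a smooth strictly $\theta$-psh function on a neighbourhood of $W$. Multiplying by a cut-off function equal to $1$ near $W$ completes the induction. ∎

## 4. Diagonal potentials in the limit

**Proposition 4.1.** *Let $\mathcal Y\to B$ be a family of relative dimension $p\ge1$, and let $t_j\to t_0$. Let $\theta_j$ be closed real $(1,1)$-forms on $Y_{t_j}$ that represent Kähler classes and converge smoothly to $\theta$ on $Y_{t_0}$. If $\int\theta_j^p\ge c>0$, then $\theta$ has a diagonal potential.*

*Proof.* Put $\Theta_j=\mathrm{pr}_1^*\theta_j+\mathrm{pr}_2^*\theta_j$, so that $\int\Theta_j^{2p}\ge c^2$. Shrink $B$ and fix a Hermitian form $\gamma$ on $\mathcal Y\times_B\mathcal Y$.

Cover the relative diagonal by finitely many charts $(z,w,t)$, with $z,w\in\mathbb C^p$, in which it is given by $w=0$. Patching the functions $|w|^2$ gives a smooth function $q\ge0$ on $\mathcal Y\times_B\mathcal Y$ that vanishes exactly on the diagonal. In each chart,

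$$
q=h_{z,t}(w)+O(|w|^3),
$$

where $h_{z,t}$ is a positive Hermitian form and the remainder is smooth.

For $0<r\le1$ put $s^2=q+r^2$ and $\psi_r=\log s^2$. For a vector $\xi$ tangent to a fibre,

$$
(\psi_r)_{\xi\bar\xi}=\frac{(q+r^2)\,q_{\xi\bar\xi}-|q_\xi|^2}{s^4}.
$$

Near the diagonal this is at most $C$ for unit vectors in the $z$-directions, and at most $Cs^{-2}$ for unit vectors in the $w$-directions. For the radial vector $\xi=w/|w|$, the terms of order $|w|^2$ in the numerator cancel, so

$$
(\psi_r)_{\xi\bar\xi}\le C(s^{-1}+r^2s^{-4}).
$$

At $w=0$ this last bound holds for every unit vector.

Let $0<\delta\le1$, and let $U=\{q\le\rho^2\}$ with $\rho$ small. Suppose that a positive form $\omega$ satisfies $\omega\le\Theta_j+\delta\,dd^c\psi_r$ at a point of $U$ over $t_j$. Hadamard's inequality bounds its determinant by the product of its diagonal entries. At that point we get

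$$
\omega^{2p}\le F_r\,\gamma^{2p},\qquad F_r=C\big(s^{1-2p}+\delta r^2s^{-2p-2}\big),
\tag{4.1}
$$

with $C$ independent of $j,r,\delta,\rho$. Integrating first in $w\in\mathbb C^p$ shows that the integral of $F_r\gamma^{2p}$ over each fibre of $U$ is at most $C'(\rho+\delta)$. Fix $\rho$ and $\delta$ so that this is less than $c^2$.

Take $r=1/j$. By (F6) there is a smooth function $g_j$ with $\sup g_j=0$ such that $\omega_j=\Theta_j+dd^cg_j$ is Kähler and $\omega_j^{2p}>F_r\gamma^{2p}$ on $U$. By (4.1), $g_j-\delta\psi_r$ has no local maximum in $\{q<\rho^2\}$. Therefore

$$
g_j\le\delta\log(q+j^{-2})-\delta\log\rho^2\quad\text{on }U.
$$

By (F1), a subsequence converges to a $(\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta)$-psh function $g$ on $Y_{t_0}\times Y_{t_0}$. It satisfies $g\le\delta\log q+O(1)$, so it is a diagonal potential. ∎

## 5. Very general fibres

Let $\mathcal X\to B$ be as in Theorem A.

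**Lemma 5.1.** *There is a thin set $E_1\subset B$ with the following property. Let $t_0\notin E_1$ and let $Z\subset X_{t_0}$ be an irreducible analytic set. Then over a neighbourhood of $t_0$ there are a family $\mathcal Y$, a holomorphic map $f:\mathcal Y\to\mathcal X$ over the base, and an effective divisor on $\mathcal Y$, which restrict at $t_0$ to a good resolution of $Z$.*

*Proof.* Let $S\to B$ be a holomorphic map from a connected manifold, and let $\mathcal Z\subset\mathcal X\times_BS$ be a closed analytic subset. We claim that there are countably many manifolds $S_i\to B$ with the following property. Over each $S_i$ there is a proper submersion $\mathcal Y_i\to S_i$, with a map $\mathcal Y_i\to\mathcal X$ over $B$ and an effective divisor, and every irreducible fibre $\mathcal Z_s$ has a good resolution among the fibres of these data.

We use induction on $\dim S$. Treating irreducible components separately, assume that $\mathcal Z$ has pure dimension. Cover $S$ by countably many relatively compact balls. Over such a ball, take an embedded resolution $\mathcal Y\to\mathcal Z$ by finitely many blow-ups. Let $D$ be an effective divisor supported on the whole exceptional set, with $-D$ relatively ample.

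By generic smoothness and semicontinuity of fibre dimension, there is a proper analytic subset $S'$ of the ball outside which $\mathcal Y\to S$ is a submersion and $D$ contains no component of a fibre. If $s\notin S'$ and $\mathcal Z_s$ is irreducible, then $Y_s\setminus D$ is isomorphic to a Zariski open subset of $\mathcal Z_s$. So $Y_s$ is connected and is a good resolution. The set $S'$ is a countable union of manifolds of smaller dimension, and the claim follows by induction.

The relative Douady space of $\mathcal X/B$ has countably many irreducible components [Fu], so it is a countable union of manifolds. Apply the claim to the universal family over each of them. Let $E_1$ be the union of the sets of critical values of all the resulting maps $S_i\to B$.

If $t_0\notin E_1$, the map $S_i\to B$ has a local section through each point above $t_0$. Pull back the data along such a section. ∎

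Let $E_0\subset B$ be the proper analytic subset where some Hodge number exceeds its minimum, and put $E=E_0\cup E_1$.

By Frölicher's inequality, Kähler fibres have minimal Hodge numbers. So the Frölicher spectral sequence degenerates at the first page over $B\setminus E_0$. There the Hodge filtration $F^2_t\subset F^1_t\subset H_{\mathbb C}$ consists of holomorphic subbundles whose ranks add up to $b_2$.

Call $t$ *pure* if $F^1_t\cap\overline{F^2_t}=0$. This condition is open and holds on $B_K$. At pure points there is a smoothly varying splitting

$$
H=V_t\oplus W_t,\qquad V_t=H\cap F^1_t,\qquad W_t=\{\sigma+\bar\sigma:\sigma\in F^2_t\}.
$$

Thus $\nabla^{1,1}$ is defined on the whole pure locus: a section $a(s)\in V_{t(s)}$ is parallel when $\dot a(s)\in W_{t(s)}$. For $t\in B_K$, let $K_t\subset V_t$ be the Kähler cone.

**Lemma 5.2.** *Let $B'\subset B_K$ be a ball.*

(a) *Parallel transport along piecewise smooth paths in $B'\setminus E$ identifies the Kähler cones.*

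(b) *Suppose that $H=V_{t'}\oplus W_t$ for all $t,t'\in B'$. Then for $t,t'\in B'\setminus E$, the projection onto $V_{t'}$ along $W_t$ maps $K_t$ into $K_{t'}$.*

*Proof.* Fix a nonzero homology class $z$ of degree $2p>0$. Consider the set of $t\in B'$ for which $z$ is the class of an effective cycle on $X_t$. This set is closed by Bishop's compactness theorem, because (F4) bounds the volumes locally. By Lemma 5.1 it contains a neighbourhood of each of its points outside $E$. Since $B'\setminus E$ is connected, the set of effective classes is the same for all $t\in B'\setminus E$.

Let $\mathcal P\subset H$ be the set of $x$ with $x^p\cdot z>0$ for all these classes $z$. By (F5), $K_t$ is a connected component of $\mathcal P\cap V_t$ for $t\in B'\setminus E$.

(a) Let $P_s$ denote parallel transport along the path. If $a(s)$ is parallel, then

$$
\frac d{ds}(a^p\cdot z)=p\,\dot a\,a^{p-1}\cdot z=0,
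\tag{5.1}
$$

because $\dot a$ has type $(2,0)+(0,2)$. Hence $P_s^{-1}K_{t(s)}$ is a component of $\mathcal P\cap V_{t(0)}$. By (F4), this component is locally constant in $s$.

(b) Let $a\in K_t$, let $\sigma\in F^2_t$, and let $Z$ be a nonzero effective $p$-cycle on $X_t$. In the expansion of $\int_Z(a+\sigma+\bar\sigma)^p$, only the terms $\int_Za^{p-2k}\sigma^k\bar\sigma^k$ survive. They are nonnegative, and the one with $k=0$ is positive. So $a+W_t\subset\mathcal P$.

Join $t$ to $t'$ by a path in $B'\setminus E$, and let $a(s)$ be the projection of $a$ onto $V_{t(s)}$ along $W_t$. Then $P_s^{-1}a(s)$ is a path in $\mathcal P\cap V_t$ starting in $K_t$, so it stays in $K_t$. Now apply (a). ∎

**Proposition 5.3.** *If $t_0\in\overline{B_K}\setminus E$ is pure, then $X_{t_0}$ is Kähler.*

*Proof.* Suppose not. In a ball of pure points around $t_0$, join a point of $B_K\setminus E$ to $t_0$ by a path avoiding $E$. Stop at the first non-Kähler fibre and rename that point $t_0$. We obtain a path $t:[0,1]\to B\setminus E$ of pure points, with $t(1)=t_0$ and $t(s)\in B_K$ for $s<1$.

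Transport a Kähler class along this path. The resulting classes $a(s)$ are Kähler for $s<1$ by Lemma 5.2. They converge as $s\to1$, because $t_0$ is pure.

Take $s_j\to1$, put $t_j=t(s_j)$, and choose smoothly convergent closed real forms $\zeta_j$ representing $a(s_j)$. With $G$ the Green operator on $X_{t_j}$, put

$$
b_j=\bar\partial^*G\,\zeta_j^{0,2},\qquad\theta_j=\zeta_j-d(b_j+\bar b_j).
$$

Then $\theta_j$ is a closed real $(1,1)$-form representing $a(s_j)$. Since $t_0\notin E_0$, (F4) shows that $\theta_j$ converges smoothly to a closed real $(1,1)$-form $\theta$ on $X_{t_0}$.

Let $Z\subseteq X_{t_0}$ be irreducible of dimension $p\ge1$, and take $f:\mathcal Y\to\mathcal X$ from Lemma 5.1. For $t$ near $t_0$, the map $f_t$ is an immersion somewhere, and $\mathcal O(-D)$ is still positive on $\ker df_t$. Thus for $s<1$ near $1$, the manifold $Y_{t(s)}$ is Kähler and $\int_{Y_{t(s)}}f^*a(s)^p>0$. This integral is independent of $s$, by the computation (5.1).

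Add to $f^*\theta_j$ a Kähler form on $Y_{t_j}$, scaled so that it tends smoothly to zero. Proposition 4.1 applies and gives a diagonal potential for $f^*\theta$ on $Y_{t_0}$.

Since $Z$ was arbitrary, Theorem C shows that $X_{t_0}$ is Kähler, a contradiction. ∎

## 6. The Hodge decomposition does not degenerate

In this section the base is a disc $\Delta$, the fibres have dimension $n\ge2$, and $0$ lies in the closure of the Kähler locus. We shrink $\Delta$ freely, so that $E_0\subset\{0\}$. We add $0$ to the countable set $E$ and write $\Delta^*=\Delta\setminus\{0\}$. Fix a smooth family of Gauduchon forms $\gamma_t$, that is, Hermitian forms with $dd^c\gamma_t^{n-1}=0$; see [Po] or [Li2, Lemma 3.1].

The sheaf $\pi_*\Omega^2_{\mathcal X/\Delta}$ is torsion free, hence free. Let $\sigma_1,\dots,\sigma_h$ be a basis. For $t\ne0$ these forms restrict to a basis of the holomorphic $2$-forms on $X_t$, and they are closed on $X_t$. They remain linearly independent on $X_0$, because a section vanishing there is divisible by $t$.

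Their classes $s_i(t)\in H_{\mathbb C}$ are holomorphic on $\Delta$ and form a basis of $F^2_t$ for $t\neq0$. For $\sigma\in F^2_t$, let $\|\sigma\|$ be the norm of its coefficient vector in this basis. Then $|\sigma|\le C\|\sigma\|$.

Lift $\sigma_i$ to a smooth $(2,0)$-form $\tilde\sigma_i$ on $\mathcal X$, and lift $\partial/\partial t$ to a smooth $(1,0)$-vector field $v$. By Cartan's formula, $s_i'(t)$ is represented by $(\iota_vd\tilde\sigma_i)|_{X_t}$. Hence:

$$
s_i(t)\text{ and }s_i'(t)\text{ have uniformly bounded closed representatives with no }(0,2)\text{-part.}
\tag{6.1}
$$

**Lemma 6.1.** *There are linear maps $R_t:H_{\mathbb C}\to\mathbb C^h$, holomorphic on $\Delta$, with $\ker R_t=F^1_t$ for $t\ne0$. There are also linear forms $\lambda_t$ on $H_{\mathbb C}$, holomorphic on $\Delta^*$ and meromorphic at $0$, with the following properties, where $m_t=\operatorname{Re}\lambda_t$ and $t\neq0$.*

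(a) *If $\omega$ is a Kähler form on $X_t$ with class $a$, then $|a|+\int\omega\wedge\gamma_t^{n-1}\le Cm_t(a)$.*

(b) *For $\sigma\in F^2_t$ we have $|\lambda_t'(\sigma)|\le C\|\sigma\|$.*

(c) *If $t_j\to0$, $a_j\in K_{t_j}$, and $m_{t_j}(a_j)$ is bounded, then a subsequence of the $a_j$ has smoothly convergent closed real $(1,1)$-representatives.*

When $0\notin E_0$, there is no torsion in the proof below and $\lambda_t$ is constant. Only that case is needed for Theorem A.

*Proof.* We have $H^q(\mathcal X,\mathcal O)=\Gamma(\Delta,R^q\pi_*\mathcal O)$. Write

$$
R^2\pi_*\mathcal O=\mathcal O^h\oplus\bigoplus_{i=1}^k\mathcal O/(t^{N_i}),\qquad N_i\ge1.
$$

Represent the free generators by $\bar\partial$-closed $(0,2)$-forms $e'=(e'_l)$ on $\mathcal X$, and the torsion generators by $e=(e_i)$. Choose $(0,1)$-forms $b=(b_i)$ with $\bar\partial b_i=t^{N_i}e_i$.

Choose closed forms $\zeta(x)$ on $\mathcal X$ representing $x\in H_{\mathbb C}$, linear in $x$ and real for real $x$. Then

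$$
\zeta(x)^{0,2}=R_t(x)\cdot e'+\tau_t(x)\cdot e+\bar\partial c(x),
$$

where $R_t,\tau_t$ are holomorphic in $t$, and $R_t,\tau_t,c$ are linear in $x$. Base change over $\Delta^*$ gives $\ker R_t=F^1_t$. Put $\beta_t(x)=(t^{-N_i}\tau_{t,i}(x))_i\in\mathbb C^k$. For $t\ne0$ and $x\in F^1_t$,

$$
\zeta(x)^{0,2}=\bar\partial\big(c(x)+\beta_t(x)\cdot b\big)\quad\text{on }X_t.
\tag{6.2}
$$

*Claim.* If $t\neq0$ and $\xi$ is a closed $2$-form on $X_t$ with class $x$ and $\xi^{0,2}=0$, then

$$
|x|+|\beta_t(x)|\le C\|\xi\|_{L^1}.
\tag{6.3}
$$

The bound for $|x|$ follows by pairing with fixed closed forms. For the other bound, use the long exact sequence of

$$
0\to\mathcal O_{\mathcal X}\xrightarrow{\,t\,}\mathcal O_{\mathcal X}\to\mathcal O_{X_0}\to0.
$$

Since constants extend, $R^1\pi_*\mathcal O$ is free. Let $b'=(b'_l)$ be $\bar\partial$-closed forms representing a basis. They restrict to a basis of $H^1(X_t,\mathcal O)$ for $t\ne0$. On $X_0$ they give a basis of the kernel of the connecting map $H^1(X_0,\mathcal O)\to H^2(\mathcal X,\mathcal O)$. This map sends the classes $[b_i|_{X_0}]$ to the linearly independent classes $[t^{N_i-1}e_i]$. So the $b_i$ and $b'_l$ together are linearly independent in $H^1(X_0,\mathcal O)$.

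By Serre duality, choose $\bar\partial$-closed $(n,n-1)$-forms on $X_0$ dual to them. Each extends to a smooth family of $\bar\partial$-closed forms $\Psi_t$ on $X_t$: take any smooth extension $\tilde\Psi_t$ and subtract $\bar\partial^*G\bar\partial\tilde\Psi_t$, using (F4) and $h^{n,n}=1$.

Write $\zeta(x)-\xi=dw$ on $X_t$, where $w=d^*G_0(\zeta(x)-\xi)$ and $G_0$ is the Green operator of a fixed Riemannian metric. Moving $d^*G_0$ onto the test form shows that $\int w\wedge\Psi_t=O(\|\xi\|_{L^1})$.

By (6.2), the form $c(x)+\beta_t(x)\cdot b-w^{0,1}$ is $\bar\partial$-closed. So it is cohomologous to $-y\cdot b'$ for some vector $y$, and

$$
\int_{X_t}\big(\beta_t(x)\cdot b+y\cdot b'\big)\wedge\Psi_t=\int_{X_t}(w-c(x))\wedge\Psi_t=O(\|\xi\|_{L^1}).
$$

The matrix of this linear system for $(\beta_t(x),y)$ is close to the identity. This proves the claim.

For $(x,\beta)\in H\oplus\mathbb C^k$, define

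$$
\theta(x,\beta)=\zeta(x)-2\operatorname{Re}d\big(c(x)+\beta\cdot b\big),\qquad
I_t(x,\beta)=\int_{X_t}\theta(x,\beta)\wedge\gamma_t^{n-1}.
$$

The real linear forms $I_t$ depend smoothly on $t\in\Delta$. Write $I_0(x,\beta)=\mu(x)+\operatorname{Re}(\mu'\cdot\beta)$ with $\mu\in H^*$ and $\mu'\in\mathbb C^k$, and set

$$
\lambda_t(x)=\mu(x)+\mu'\cdot\beta_t(x).
$$

Let $\omega$ and $a$ be as in (a). By (6.2), $\theta(a,\beta_t(a))$ restricts to a closed $(1,1)$-form on $X_t$ in the class $a$. The $\partial\bar\partial$-lemma and the Gauduchon condition give

$$
\int\omega\wedge\gamma_t^{n-1}=I_t(a,\beta_t(a)).
$$

The left side is comparable to $\|\omega\|_{L^1}$. By (6.3), the right side differs from $m_t(a)=I_0(a,\beta_t(a))$ by at most $C|t|\,\|\omega\|_{L^1}$. After shrinking $\Delta$, we get $\|\omega\|_{L^1}\le Cm_t(a)$.

Together with (6.3), this proves (a). It also proves (c), because the pairs $(a_j,\beta_{t_j}(a_j))$ are then bounded.

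Finally, (6.1) and (6.3) show that $\lambda_t(s_i(t))$ and $\lambda_t(s_i'(t))$ are bounded holomorphic functions on $\Delta^*$, so they extend across $0$. Hence

$$
\lambda_t'(s_i)=(\lambda_t(s_i))'-\lambda_t(s_i')
$$

is bounded near $0$. This is (b). ∎

Over $\Delta^*$, the bundles $F^1$ and $F^2$ are the kernel and the image of matrices holomorphic on $\Delta$. They therefore extend to holomorphic subbundles over $\Delta$. We use these extensions to define purity at $0$. If $0\notin E_0$, this agrees with the earlier definition.

**Lemma 6.2.** *For a Kähler fibre $X_t$ with $t\ne0$, and for $a\in K_t$ and $\sigma\in F^2_t$,*

$$
\sigma\bar\sigma a^{n-2}\ge c\,\|\sigma\|^2\,\frac{a^n}{m_t(a)^2}.
\tag{6.4}
$$

*If $t_1\in\Delta$ is not pure, then for such $t$ near $t_1$,*

$$
m_t(a)^n\ge\frac{c\,a^n}{|t-t_1|}.
\tag{6.5}
$$

*The constants $c>0$ are independent of $t$, $a$ and $\sigma$.*

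*Proof.* Let $dV$ be the probability measure proportional to $\gamma_t^n$. By (F6), choose $\omega\in a$ with $\omega^n=(a^n)\,dV$. View $\sigma$ as a holomorphic form. Then

$$
\sigma\bar\sigma a^{n-2}=c_n\,a^n\int|\sigma|_\omega^2\,dV,\qquad
|\sigma|_{\gamma_t}\le|\sigma|_\omega\operatorname{tr}_{\gamma_t}\omega,
$$

with $c_n>0$. Hölder's inequality gives

$$
\Big(\int|\sigma|_{\gamma_t}^{2/3}dV\Big)^3\le\Big(\int|\sigma|_\omega^2\,dV\Big)\Big(\int\operatorname{tr}_{\gamma_t}\omega\,dV\Big)^2.
$$

The left side is at least $c\|\sigma\|^2$, because the $\sigma_i$ are independent on every fibre, including $X_0$. The last factor is at most $Cm_t(a)^2$ by Lemma 6.1(a). This proves (6.4).

If $t_1$ is not pure, choose local holomorphic sections $\sigma(t)$ of $F^2$ and $y(t)$ of $F^1$ with $\overline{\sigma(t_1)}=y(t_1)\ne0$. On a Kähler fibre, $\sigma ya^{n-2}=0$ for reasons of type. Hence

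$$
\sigma\bar\sigma a^{n-2}=\sigma(\bar\sigma-y)a^{n-2}\le C|t-t_1|\,m_t(a)^{n-2}.
$$

Since $\|\sigma(t)\|\ge c|\sigma(t)|$ is bounded below, (6.4) gives (6.5). ∎

**Proposition 6.3.** *The point $0$ is pure.*

*Proof.* Let $\Omega$ be the Kähler locus in $\Delta^*$. Let $\mathcal N$ be the closure in $\Omega\times H$ of

$$
\{(t,a):t\in\Omega\setminus E,\ a\in K_t\}.
$$

Its fibres $N_t\subset V_t$ are closed cones, and they contain $K_t$ by (F4). The inequalities $|a|\le Cm_t(a)$, (6.4) and (6.5) extend to $\mathcal N$ by continuity. Define

$$
M(t)=\min\{m_t(a):a\in N_t,\ a^n=1\}.
$$

Because $|a|\le Cm_t(a)$, the minimum is attained, and $M$ is finite, positive and lower semicontinuous on $\Omega$.

*Step 1. There is a constant $C_0>0$ with the following property. Near each $t\in\Omega$ there is a smooth function $\Phi\ge M$ with $\Phi(t)=M(t)$ and $\partial\bar\partial\Phi(t)\le C_0M(t)$.* Here $\partial$ and $\bar\partial$ denote derivatives in the base coordinate.

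Let $a$ attain $M(t)$. For $s$ near $t$, let $a(s)$ be the projection of $a$ onto $V_s$ along $W_t$. By Lemma 5.2(b) and passage to the closure, $a(s)\in N_s$. So we may take

$$
\Phi(s)=\frac{m_s(a(s))}{(a(s)^n)^{1/n}}.
$$

All derivatives of $a(s)$ lie in $F^2_t\oplus\overline{F^2_t}$. Applying $\bar\partial$ to the identity $R_sa(s)=0$ shows that

$$
\sigma:=\bar\partial a(t)\in F^1_t\cap\big(F^2_t\oplus\overline{F^2_t}\big)=F^2_t.
$$

Applying $\partial\bar\partial$ gives $R_t'\sigma+R_t\,\partial\bar\partial a(t)=0$. By (6.1), we have $R_t's_i=-R_ts_i'=0$, so $R_t'\sigma=0$. Thus the real class $\partial\bar\partial a(t)$ lies in $V_t\cap W_t$ and vanishes.

At $s=t$ we therefore have $\bar\partial a=\sigma$, $\partial a=\bar\sigma$ and $\partial\bar\partial a=0$. It follows that the first derivatives of $a(s)^n$ vanish there, and that

$$
\partial\bar\partial\big(a(s)^n\big)=n(n-1)\,\sigma\bar\sigma a^{n-2},\qquad
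\partial\bar\partial\big(m_s(a(s))\big)=\operatorname{Re}\lambda_t'(\sigma).
$$

Using Lemma 6.1(b) and (6.4), we conclude that

$$
\partial\bar\partial\Phi(t)=\operatorname{Re}\lambda_t'(\sigma)-(n-1)M(t)\,\sigma\bar\sigma a^{n-2}
\le C\|\sigma\|-\frac{c\|\sigma\|^2}{M(t)}\le C_0M(t).
$$

*Step 2: the minimum principle.* Suppose that $0$ is not pure. Put $\alpha=1/(2n)$, and choose $r>0$ so small that $\{|t|\le r\}\subset\Delta$ and $\alpha^2\ge4C_0r^2$. On $0<|t|<r$, the function

$$
\psi(t)=|t|^{-\alpha}-r^{-\alpha}
$$

is positive and satisfies $\partial\bar\partial\psi\ge C_0\psi$.

Enumerate $E\cap\{|t|<r\}$ as $z_1,z_2,\dots$ and set

$$
P(t)=\sum_j2^{-j}\log\frac{2r}{|t-z_j|}.
$$

On $|t|<r$ this function is nonnegative and superharmonic. It is finite almost everywhere and tends to $+\infty$ at each $z_j$.

The open set $\Omega_r=\Omega\cap\{|t|<r\}$ is nonempty. For $\Lambda>0$, consider the lower semicontinuous function $u=M+P-\Lambda\psi$ on $\Omega_r$. Its lower limit is nonnegative at every boundary point:

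- On $|t|=r$, this holds because $\psi\to0$.
- At $0$, (6.5) gives $M\ge c|t|^{-1/n}$, which dominates $\Lambda\psi$.
- Any other boundary point lies in $E$ or is not pure, by Proposition 5.3. In the first case $P\to+\infty$. In the second, $M\to+\infty$ by (6.5).

If $u$ were negative somewhere, it would attain a negative minimum at some $t\in\Omega_r$. With $\Phi$ from Step 1, the function $\Phi-\Lambda\psi+P$ would then have a local minimum at $t$. But

$$
\partial\bar\partial(\Phi-\Lambda\psi)(t)\le C_0(M-\Lambda\psi)(t)<0,
$$

and $P$ is superharmonic. So the means of $\Phi-\Lambda\psi+P$ over small circles around $t$ are strictly less than its value at $t$, which is impossible.

Hence $M+P\ge\Lambda\psi$ on $\Omega_r$ for every $\Lambda$. This is absurd at a point where $P$ is finite. ∎

## 7. Proofs of the main theorems

We may assume that $n\ge2$ and $\dim B\ge1$.

**Proof of Theorem A.** Take $E$ as in §5. The set $B_K\setminus E$ is nonempty and open in the connected space $B\setminus E$. By Proposition 5.3 it is also closed there, provided that every $t_0\in\overline{B_K}\setminus E$ is pure.

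If $\dim B=1$, purity is Proposition 6.3. So in that case all fibres outside $E$ are Kähler, and the Kähler locus is dense.

In general, take a coordinate ball centred at $t_0$, and in it a linear disc through $t_0$ and a point of $B_K$. By the case of curves, Kähler fibres are dense in this disc. Proposition 6.3 applies to the disc. Since $t_0\notin E_0$, it shows that $t_0$ is pure.

Thus $B\setminus E\subset B_K$. The statement about cones follows from Lemma 5.2(a) by subdividing paths. ∎

**Proof of Theorem B.** By Theorem A, the given fibre is the central fibre $X_0$ of a family over a disc whose fibres are Kähler outside a countable set $E\ni0$. We use the notation of §6. By Proposition 6.3, the bundle $V$ and the connection $\nabla^{1,1}$ extend smoothly across $0$.

Call a ray from $0$ *good* if it avoids $E\setminus\{0\}$. All but countably many rays are good. Transport a Kähler class of volume $1$ along a good ray to $0$, and then radially outwards. This gives a smooth section $a(t)$ of $V$ near $0$.

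A path through $0$ along two good rays can be replaced by one that detours along an arbitrarily small circle avoiding $E$. So Lemma 5.2(a) shows that $a(t)\in\overline{K_t}$ and $a(t)^n=1$ for every $t\ne0$ on a good ray.

Since $\lambda_t$ is meromorphic,

$$
m_t(a(t))=\operatorname{Re}\big(t^{-N}v(t)\big)
$$

for some $N\geq0$ and some smooth function $v$. A Taylor monomial $t^k\bar t^l$ of $v$ with $k+l<N$ contributes zero to the mean over a circle centred at $0$, since $k-l-N\neq0$. The Taylor remainder contributes $O(1)$. So these means are bounded, and there are points $t_j\to0$ on good rays with $m_{t_j}(a(t_j))\le C$.

Perturbing slightly, we obtain Kähler classes $a_j$ on $X_{t_j}$ with $a_j^n\ge1/2$ and $m_{t_j}(a_j)\le C+1$. By Lemma 6.1(c), after passing to a subsequence they have closed real $(1,1)$-representatives $\theta_j$ converging smoothly to a form $\theta$ on $X_0$.

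Proposition 4.1 gives a diagonal potential for $\theta$. If $X_0$ has no proper analytic subset of positive dimension, Theorem C shows that $X_0$ is Kähler.

In general, use (F6) to choose Kähler forms $\omega_j=\theta_j+dd^c\varphi_j$ with $\sup\varphi_j=0$ and $\omega_j^n\ge c\gamma_{t_j}^n$. By (F1), a subsequence converges to a closed positive current $T$ on $X_0$.

In each of finitely many product charts, $\det\omega_j\ge c'>0$. Since $\det^{1/n}$ is concave on positive matrices, the same bound holds for the convolutions of $\omega_j$, and hence for the convolutions of $T$. These converge to $T_{ac}$ almost everywhere. Thus $\det T_{ac}\ge c'$ almost everywhere, and $\int_{X_0}T_{ac}^n>0$. ∎
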